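\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{mainlem}[theorem]{Main Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}{Question}
\newtheorem*{maintheoremA}{Main Theorem A}
\newtheorem*{maintheoremB}{Main Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defin}{Definition}

\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\renewcommand{\AA}{{\mathbb A}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Cl}{{\mathcal C}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\bb}{{\mathfrak b}}
\newcommand{\cc}{{\mathfrak c}}
\newcommand{\dd}{{\mathfrak d}}
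\newcommand{\add}{{\mathsf{add}}}
\newcommand{\cov}{{\mathsf{cov}}}
\newcommand{\non}{{\mathsf{non}}}
\newcommand{\cof}{{\mathsf{cof}}}
\newcommand{\dom}{{\mathrm{dom}}}
\newcommand{\ro}{{\mathrm{r.o.}}}
\newcommand{\zero}{{\mathbf 0}}
\newcommand{\Bool}{[\![}
\newcommand{\Boor}{]\!]}
\newcommand{\re}{{\upharpoonright}}
\newcommand{\du}{\mathbin{\dot\cup}}
\newcommand{\sub}{\subseteq}
\newcommand{\sem}{\setminus}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\omom}{\omega^\omega}
\newcommand{\omlom}{\omega^{<\omega}}

\title{Shattered Models inside a Collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We give a short proof of Brendle's theorem that, for regular uncountable $\kappa<\lambda$, some ccc
forcing makes $\bb=\cov(\M)=\non(\N)=\kappa$ and $\dd=\cov(\N)=\non(\M)=\lambda$. The model is found inside an
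extension by a collapse, Hechler forcing and a measure algebra. Its chain condition is proved by averaging
over a finite set, and neither amalgamations nor preservation theorems for limit stages are needed. The same proof
gives the consistency of $\cov(\M)=\kappa<\bb=\lambda$, which solves a problem of Brendle.
\end{abstract}

\section*{Introduction}

The ideal $\M$ of meager sets and the ideal $\N$ of null sets are the two classical notions of smallness on the real
line, and cardinal invariants are a way of testing how far the analogy between them goes. For either ideal $\I$, the
{\em covering number} $\cov(\I)$ counts how many members of $\I$ it takes to cover the reals, and the {\em uniformity}
$\non(\I)$ counts how many reals it takes to form a set outside $\I$. By Rothberger's
Theorem~\cite[Theorem 2.1.7]{BJ95},
\[ \cov(\M)\leq\non(\N) \qquad\mbox{and}\qquad \cov(\N)\leq\non(\M). \]
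Adding many Cohen reals makes the first pair large and the second equal to $\aleph_1$. Adding many random reals does
the opposite.

On the Cohen side, $\aleph_1$ can be replaced by a larger value with a finite support iteration. On the random side this
method fails, since the Cohen reals arising at limit stages force $\non(\M)\leq\cov(\M)$. Miller~\cite{Mi81} asked whether
$\aleph_1<\cov(\M)<\non(\M)$ is consistent, and four decades later Brendle answered the question.

\begin{maintheoremA}[Brendle~\cite{Br23}]
For any regular uncountable $\kappa<\lambda$, some ccc forcing forces $\cov(\M)=\non(\N)=\kappa$ and
$\cov(\N)=\non(\M)=\lambda$.
\end{maintheoremA}

We keep Brendle's picture of what the model should contain. There are random reals $r_\alpha$ indexed by the disjoint
union $\kappa\du\lambda$. For each $(\zeta,\eta)\in\kappa\times\lambda$ there is a real $c_{\zeta,\eta}$ that is Cohen over
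the $r_\alpha$ with $\alpha\in\zeta\du\eta$, while the other $r_\alpha$ are random over it. The difficulty is that these
demands do not fit into any linear order of adding the reals. In~\cite{Br23}, which contains the only earlier proof known
to us, they are met by a {\em shattered iteration}. This requires a theory of correct diagrams, a new limit construction,
and, for the ccc, coherent systems of finitely additive measures that have to be carried through all stages.

Our approach is to add all random reals last. What we add before them is only a rule for computing $c_{\zeta,\eta}$, namely
a generic enumeration of the clopen sets depending on the coordinates in $\zeta\du\eta$. The real $c_{\zeta,\eta}$ records
which of these sets contain the random point. The required genericity is then easy to check. The enumerations collapse
cardinals, so we discard them and keep just the reals. The submodel obtained in this way is a ccc extension, essentially
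because at any given point a clopen set looks like either the empty set or the whole space. This is the content of Main
Lemma~\ref{average}.

The same construction controls the {\em unbounding number} $\bb$ and the {\em dominating number} $\dd$, the least sizes of an
unbounded and of a cofinal subset of $\omom$ under eventual domination $\leq^*$. We insert Hechler reals between the
collapse and the random reals and obtain Brendle's stronger result.

\begin{maintheoremB}[Brendle~\cite{Br23}]
For any regular uncountable $\kappa<\lambda$, some ccc forcing forces $\bb=\cov(\M)=\non(\N)=\kappa$ and
$\dd=\cov(\N)=\non(\M)=\lambda$.
\end{maintheoremB}

No assumption on the ground model is made. Adding the Hechler reals in a different order solves a problem
posed in~\cite[Section 7]{Br23}.

\begin{theoremC}
For any regular uncountable $\kappa<\lambda$, some ccc forcing forces $\cov(\M)=\non(\N)=\kappa$ and
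$\bb=\dd=\cov(\N)=\non(\M)=\lambda$.
\end{theoremC}

Section~\ref{clopen} shows how clopen sets produce Cohen reals. For countably many coordinates this amounts to
Pawlikowski's theorem~\cite{Pa86} that random-then-Cohen forcing embeds into Cohen-then-random forcing.
Section~\ref{large} sets up the large extension, using Hechler's nonlinear iteration~\cite{He74} (see also~\cite{Bu97}).
Section~\ref{small} isolates the ccc subalgebra by a count in the style of Kelley's intersection numbers~\cite{Ke59}.
In Section~\ref{values} we read off the cardinals, in the same way as in~\cite{Br23}, and this completes the three proofs.
Section~\ref{problems} contains supplements. No result of~\cite{Br23} is used.

\bigskip

\noindent\underline{Notation}. For background see~\cite{BJ95,Je03}. We write cBa for complete Boolean algebra, $\ro(\PP)$ for
the cBa associated with a partial order $\PP$, and $\Bool\varphi\Boor$ for Boolean values. The {\em Baire sets} of a product of
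copies of $2^\omega$ and $\omom$ form the $\sigma$-algebra generated by the basic clopen sets. Each has a countable code, by
which it is reinterpreted in larger models. The product measure on any space $(2^\omega)^B$ is denoted by $\mu$.

Let $M$ be a transitive model of ZFC and $B\in M$. A point $r\in(2^\omega)^B$ is {\em random} over $M$ if it avoids all null
Baire sets coded in $M$, or equivalently, if it is generic for the measure algebra of $M$. It is then random over any smaller such
model as well. We use three standard facts about such $r$ (see~\cite{Ku84} and~\cite[Chapter 3]{BJ95}).
\begin{itemize}
\item[(R1)] Each real of $M[r]$ is the value at $r$ of a Baire measurable function coded in $M$.
\item[(R2)] If $B'\sub B$ is in $M$, then $r\re B'$ is random over $M$, and $r_\alpha$ is random over $M[r\re B']$ for all
$\alpha\in B\sem B'$.
\item[(R3)] Each member of $\omom\cap M[r]$ is dominated by a member of $\omom\cap M$.
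\end{itemize}

\section{Cohen reals from clopen sets}\label{clopen}

Given a finite or infinite sequence $v$ of sets and a point $z$, let $v\la z\ra$ be the binary sequence of the same length with
\[ v\la z\ra(n)=1 \iff z\in v(n). \]

\begin{lem}[Cohen reals over a random extension]\label{cohen}
Let $M$ be a transitive model of ZFC, $B\in M$, and $\Cl$ the algebra of clopen subsets of $(2^\omega)^B$. Suppose
$f:\omega\to\Cl$ is $\Cl^{<\omega}$-generic over $M$ and $r\in(2^\omega)^B$ is random over $M[f]$. Then $f\la r\ra$ is
Cohen over $M[r]$.
\end{lem}

\begin{proof}
Let $U\in M[r]$ be a dense open subset of the partial order $2^{<\omega}$. By (R1), $U=U_r$ for a Baire measurable map
$z\mapsto U_z$ coded in $M$. Setting $U_z=2^{<\omega}$ where necessary, we may assume that all $U_z$ are dense open. For
$v\in\Cl^{<\omega}$ put $Z_v=\{z: v\la z\ra\in U_z\}$.

Working in $M$, we show that $\{v:\mu(Z_v)>1-\epsilon\}$ is dense for each $\epsilon>0$. Let $u\in\Cl^{<\omega}$. For every $z$,
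the set $U_z$ contains extensions of $u\la z\ra$ of all sufficiently large lengths. So there is $m>|u|$ such that, for all $z$
outside a set of measure $<\epsilon/2$, it contains one of length $m$. Let $\tau(z)$ be the lexicographically first such extension,
if there is one. Extend $u$ to $v\in\Cl^m$ by choosing, for $|u|\leq n<m$, a clopen set $v(n)$ which differs from
$\{z:\tau(z)\mbox{ is defined and }\tau(z)(n)=1\}$ by a set of measure $<\epsilon/(2m)$. Then $v\la z\ra=\tau(z)\in U_z$
outside a set of measure $<\epsilon$, as desired.

By genericity, $\bigcup_m Z_{f\re m}$ has measure one. This set is coded in $M[f]$, so it contains $r$. Thus an initial
segment of $f\la r\ra$ belongs to $U_r=U$.
\end{proof}

\section{The large extension}\label{large}

Fix regular uncountable $\kappa<\lambda$ in the ground model $V$. Let
\[ A=\kappa\du\lambda,\qquad \Omega=(2^\omega)^A,\qquad I=\kappa\times\lambda, \]
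and order $I$ coordinatewise by $\leq$. For $i=(\zeta,\eta)\in I$, let $A_i=\zeta\du\eta\sub A$, and let $\Cl_i$ be the algebra
of clopen subsets of $\Omega$ that depend only on coordinates in $A_i$. Clopen sets have finite codes, so we regard $\Cl_i$ as the
same set in all models.

Also fix in $V$ a wellfounded strict partial order $\prec$ on $I$ extending $<$, and put $J_i=\{j:j\prec i\}$. For Main Theorems
A and B the reader may take $\prec$ to be $<$. We force in three steps.

\begin{defin}[the collapse]
$\PP$ is the set of finite partial functions $p$ on $I\times\omega$ with $p(i,n)\in\Cl_i$, ordered by reverse inclusion. We
identify a generic filter with its union $F$, and we write $F_i=F(i,\cdot)$ and $V_i=V[F\re(J_i\times\omega)]$. For $p\in\PP$,
let $F[p]$ be the function that agrees with $p$ on $\dom(p)$ and with $F$ elsewhere. \hfill$\dashv$
\end{defin}

\begin{defin}[the Hechler iteration]
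In $V[F]$ we define partial orders $\HH_i$ by recursion on $\prec$. A condition in $\HH_i$ is a finite partial function $h$ on
$J_i$ with values $h(j)=(s^h_j,\Phi^h_j)$, where $s^h_j\in\omlom$ and $\Phi^h_j\in V_j$ is a finite set of nice $\HH_j$-names
for members of $\omom$. Put $h'\leq h$ if $\dom(h')\supseteq\dom(h)$ and, for all $j\in\dom(h)$,
\begin{itemize}
\item $s^{h'}_j\supseteq s^h_j$ and $\Phi^{h'}_j\supseteq\Phi^h_j$, and
\item $h'\re J_j\Vdash_{\HH_j}\dot g(n)\leq s^{h'}_j(n)$ whenever $\dot g\in\Phi^h_j$ and $|s^h_j|\leq n<|s^{h'}_j|$.
\end{itemize}
The recursion up to $i$ refers only to the models $V_j$ with $j\prec i$, so $\HH_i\in V_i$. Define $\HH$ in the same way, with $I$
in place of $J_i$. The {\em stem} of $h$ is the function $\la s^h_j:j\in\dom(h)\ra$. Two stems are {\em compatible} if they are equal
on their common domain. \hfill$\dashv$
\end{defin}

Let $H$ be $\HH$-generic over $V[F]$, and put
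\[ d_i=\bigcup\{s^h_i:h\in H,\ i\in\dom(h)\},\qquad H_i=H\cap\HH_i,\qquad W_i=V_i[H_i]. \]

\begin{lem}[basic properties of the first two steps]\label{basic}~
\begin{enumerate}
\item For $p\in\PP$, $F[p]$ is $\PP$-generic over $V$ and gives the same $V[F]$ and the same $\HH$ as $F$.
\item Finitely many conditions of $\HH$ with pairwise compatible stems have a common extension.
\item $H_i$ is $\HH_i$-generic over $V[F]$, and $d_i\in\omom$ dominates $\omom\cap W_i$.
\item If $j\not\prec i$, then $F_j$ is $\Cl_j^{<\omega}$-generic over $W_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) $F[p]$ is the image of $F$ under the automorphism of $\PP$ in $V$ that exchanges the values $F(u)$ and $p(u)$ at each
$u\in\dom(p)$. A finite change of $F$ changes neither $V[F]$ nor any $V_j$, and $\HH$ is defined from these models.

(ii) Take the union of the stems and, at each coordinate, the union of the sets of names.

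(iii) Restriction to $J_i$ preserves the order. If $h\in\HH$ and $k\leq h\re J_i$ in $\HH_i$, then $k\cup h\re(I\sem J_i)$ extends
both $h$ and $k$, because $J_i$ is $\prec$-downward closed. This gives the genericity of $H_i$. Given $h$ with $i\in\dom(h)$,
we may choose $k$ to decide any finite number of values of the names in $\Phi^h_i$, and then lengthen $s^h_i$ accordingly. So
$d_i\in\omom$. Each $g\in\omom\cap W_i$ has a nice name $\dot g\in V_i$. By density, $\dot g\in\Phi^h_i$ for some $h\in H$, and
then $g(n)\leq d_i(n)$ for all $n\geq|s^h_i|$.

(iv) $V[F]$ is a generic extension of $V_i$ by the coordinates of $\PP$ outside $J_i\times\omega$, and $H_i$ is generic over $V[F]$
for a partial order in $V_i$. By the product lemma, these coordinates, which include those of $F_j$, are generic over $V_i[H_i]$.
\end{proof}

\begin{defin}[the random step]
Let $\BB$ be the measure algebra of $\Omega$ in $W=V[F][H]$, and let $r=\la r_\alpha:\alpha\in A\ra$ be random over $W$. Put
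\[ c_i=F_i\la r\ra \qquad\mbox{and}\qquad M_i=W_i[r\re A_i], \]
and let $e_i$ be the increasing enumeration of $\{n:c_i(n)=1\}$. \hfill$\dashv$
\end{defin}

Note that $j\preceq i$ implies $W_j\sub W_i$, and so $j\leq i$ implies $M_j\sub M_i$. Since $c_j$ is computed from $F_j$ and
$r\re A_j$, the sequence $\la (c_j,d_j):j<i\ra$ belongs to $M_i$.

\begin{lem}[genericity over the $M_i$]\label{generic}~
\begin{enumerate}
\item If $\alpha\in A\sem A_i$, then $r_\alpha$ is random over $M_i$.
\item $c_i$ is Cohen over $M_i$.
\item If $i\preceq j$, then $d_j$ dominates $\omom\cap M_i$.
\item If $j\not\prec i$, then no member of $\omom\cap M_i$ dominates $e_j$.
\end{enumerate}
\end{lem}

\begin{proof}
As $r$ is random over $W_i$, (i) follows from (R2), and (iii) follows from (R3) and Lemma~\ref{basic}~(iii).

Let $j\not\prec i$. By Lemma~\ref{basic}~(iv) and (R2), Lemma~\ref{cohen} applies to $W_i$, $F_j$ and $r\re A_j$. So $c_j$ is Cohen over
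$W_i[r\re A_j]$. For $j=i$ this is (ii). In general it implies that no member of $\omom\cap W_i$ dominates $e_j$, which gives (iv) by (R3).
\end{proof}

\section{The ccc subalgebra}\label{small}

We now forget $F$ and $H$ and retain only the point
\[ x=(r,\la c_i:i\in I\ra,d)\in X=\Omega\times(2^\omega)^I\times(\omom)^I, \qquad\mbox{where } d=\la d_i:i\in I\ra. \]

\begin{defin}
In $V$, let $\EE=\ro(\PP\star\dot\HH\star\dot\BB)$ and
\[ \AA=\{\Bool\dot x\in E\Boor : E\sub X\mbox{ is a Baire set coded in }V\}\sub\EE. \]
Thus $\AA$ is a subalgebra of $\EE$ which is closed under countable sums. \hfill$\dashv$
\end{defin}

For a Baire set $E\sub X$ coded in $V$, define in $W$ the Baire set
\[ E^{F,d}=\{z\in\Omega:(z,\la F_i\la z\ra:i\in I\ra,d)\in E\}. \]
Then $x\in E$ iff $r\in E^{F,d}$. Consequently,
\begin{equation}\label{positive}
\Bool\dot x\in E\Boor\neq\zero \iff \mbox{some condition of }\PP\star\dot\HH\mbox{ forces }\mu(E^{\dot F,\dot d})>0.
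\end{equation}

For $\delta>0$ and a finite partial function $\sigma$ from $I$ to $\omlom$, let $\AA(\delta,\sigma)$ consist of those
$\Bool\dot x\in E\Boor$ for which there is $(p,\dot h)\in\PP\star\dot\HH$ with
\[ p\Vdash\mbox{``$\dot h$ has stem $\sigma$''}\qquad\mbox{and}\qquad (p,\dot h)\Vdash\mu(E^{\dot F,\dot d})>2^{|p|}\,\delta. \]
Every nonzero element of $\AA$ lies in some $\AA(1/n,\sigma)$. Indeed, by (\ref{positive}) there is a condition forcing a positive
rational lower bound for the measure. Extend $p$ to decide the stem, and then take $n$ large.

\begin{mainlem}[averaging]\label{average}
Let $N\geq 1$ and $a_k\in\AA(\delta,\sigma_k)$ for $k<N$, where the $\sigma_k$ are pairwise compatible. Then there is $Y\sub N$
with $|Y|>\delta N$ and $\prod_{k\in Y}a_k\neq\zero$.
\end{mainlem}

\begin{proof}
Let $E_k$ and $(p_k,\dot h_k)$ witness $a_k\in\AA(\delta,\sigma_k)$. Let $T\sub\PP$ be the finite set of all functions
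\[ t:\bigcup_{k<N}\dom(p_k)\to\{\emptyset,\Omega\}. \]
Take a $\PP$-generic $F$. For $t\in T$ and $k<N$, Lemma~\ref{basic}~(i) shows that $F[t][p_k]$ is generic and that it interprets
$\dot h_k$ as a condition of one and the same $\HH$. This condition has stem $\sigma_k$. By Lemma~\ref{basic}~(ii) we can take $H$
to be $\HH$-generic over $V[F]$ and to contain all these finitely many conditions. Let $d$ be given by $H$, and work in $V[F][H]$.
For all $t$ and $k$, the pair $(F[t][p_k],H)$ is $\PP\star\dot\HH$-generic over $V$ and contains $(p_k,\dot h_k)$. Hence
\begin{equation}\label{big}
\mu\big(E_k^{F[t][p_k],d}\big)>2^{|p_k|}\,\delta .
\end{equation}

Fix $k$, and write $t'\sim t$ if $t',t\in T$ agree outside $\dom(p_k)$. Each $\sim$-class has $2^{|p_k|}$ elements. Given $t\in T$
and $z\in\Omega$, define $t'\sim t$ by letting $t'(u)=\Omega$ iff $z\in p_k(u)$, for $u\in\dom(p_k)$. Then, for every
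$u\in I\times\omega$, we have $z\in F[t][p_k](u)$ iff $z\in F[t'](u)$. Therefore
\[ E_k^{F[t][p_k],d}\;\sub\;\bigcup_{t'\sim t}E_k^{F[t'],d}. \]
By (\ref{big}), the average of $\mu\big(E_k^{F[t'],d}\big)$ over each $\sim$-class exceeds $\delta$. So does the average over all of $T$.

Summing over $k$, we find a single $t\in T$ with
\[ \sum_{k<N}\mu\big(E_k^{F[t],d}\big)>\delta N. \]
The left-hand side is the integral of the function counting how many of these sets contain $z$. So there is $Y\sub N$ with
$|Y|>\delta N$ such that $\bigcap_{k\in Y}E_k^{F[t],d}$ has positive measure. Since $(F[t],H)$ is generic over $V$, (\ref{positive})
applied to $\bigcap_{k\in Y}E_k$ yields $\prod_{k\in Y}a_k\neq\zero$.
\end{proof}

\begin{cor}\label{ccc}
$\AA$ is ccc and is a complete subalgebra of $\EE$.
\end{cor}

\begin{proof}
Among uncountably many nonzero elements of $\AA$, uncountably many lie in sets $\AA(1/n,\sigma)$ with the same $n$. By the
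$\Delta$-system lemma and the countability of $\omlom$, we find $n$ of them whose $\sigma$'s are pairwise compatible. By the Main
Lemma, two of these have nonzero product.

Given $Q\sub\AA$, take a maximal antichain $Q'$ among the nonzero elements of $\AA$ lying below some member of $Q$. It is countable, so
its sum $a$ in $\EE$ belongs to $\AA$. By maximality $q-a=\zero$ for all $q\in Q$. Hence $a$ is the sum of $Q$ in $\EE$.
\end{proof}

\section{The values of the cardinals}\label{values}

Let $G$ be the $\EE$-generic filter given by $(F,H,r)$, and let $V^*=V[G\cap\AA]$. By Corollary~\ref{ccc}, $V^*$ is a ccc extension
of $V$, so $\kappa$ and $\lambda$ are regular cardinals there. Clearly $x\in V^*$.

\begin{lem}[capturing reals]\label{capture}
For every sequence $\la y_\xi:\xi<\nu\ra\in V^*$ of members of $\omom$, there is a sequence $\la i_\xi:\xi<\nu\ra\in V$ of elements
of $I$ with $y_\xi\in M_{i_\xi}$ for all $\xi$.
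\end{lem}

\begin{proof}
Work in $V$ with a sequence of $\AA$-names $\dot y_\xi$. For each $\xi$ choose Baire sets $E_{n,m}$ with
$\Bool\dot y_\xi(n)=m\Boor=\Bool\dot x\in E_{n,m}\Boor$. Their codes mention only countably many coordinates $\alpha\in A$ and
$j\in I$. Choose $i_\xi$ such that $\alpha\in A_{i_\xi}$ and $j<i_\xi$ for all of them. The restriction of $x$ to these coordinates
belongs to $M_{i_\xi}$, and $y_\xi$ is computed from it, since $y_\xi(n)=m$ iff $x\in E_{n,m}$.
\end{proof}

We apply this to members of $\omom$ and to codes of Borel sets. Membership in a coded Borel set is absolute, as are being meager, being
null, and $\leq^*$. The following facts are statements about $V^*$.

\begin{fact}\label{f1}
$\cov(\M),\bb\geq\kappa$ and $\non(\M),\dd\leq\lambda$.
\end{fact}

\begin{proof}
By Lemma~\ref{capture} and the regularity of $\kappa$ and $\lambda$, any fewer than $\kappa$ reals of $V^*$ lie in a single $M_i$.
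By Lemma~\ref{generic}~(ii) and (iii), $c_i$ avoids all meager Borel sets they code, and $d_i$ dominates them. This proves the
lower bounds. It also shows that $\{c_i:i\in I\}$ is non-meager and $\{d_i:i\in I\}$ is dominating, and $|I|=\lambda$.
\end{proof}

\begin{fact}\label{f2}
$\non(\N)\leq\kappa$ and $\cov(\N)\geq\lambda$.
\end{fact}

\begin{proof}
Each null Borel set of $V^*$ is coded in some $M_{(\zeta,\eta)}$, and then it misses $r_\zeta$ by Lemma~\ref{generic}~(i). So
$\{r_\zeta:\zeta\in\kappa\}$ is not null. Given $\nu<\lambda$ null Borel sets, Lemma~\ref{capture} puts their codes into models
$M_{(\zeta_\xi,\eta_\xi)}$, $\xi<\nu$. Choose $\eta\in\lambda$ above all $\eta_\xi$. Then $r_\eta$ avoids all these sets.
\end{proof}

Together with Rothberger's inequalities, Facts~\ref{f1} and~\ref{f2} give $\cov(\M)=\non(\N)=\kappa$ and $\cov(\N)=\non(\M)=\lambda$.
This proves Main Theorem A. The values of $\bb$ and $\dd$ depend on the choice of $\prec$.

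\begin{fact}\label{f3}
If $\prec$ is the coordinatewise order $<$, then $\bb\leq\kappa$ and $\dd\geq\lambda$.
\end{fact}

\begin{proof}
By Lemma~\ref{generic}~(iv), no real of $M_{(\zeta,\eta)}$ dominates $e_{(\zeta+1,0)}$. So $\{e_{(\zeta,0)}:\zeta<\kappa\}$ is unbounded.
Given $\nu<\lambda$ reals, capture them in models $M_{(\zeta_\xi,\eta_\xi)}$ and choose $\eta<\lambda$ above all $\eta_\xi$. Then none of
them dominates $e_{(0,\eta)}$.
\end{proof}

With Fact~\ref{f1}, this proves Main Theorem B.

\begin{fact}\label{f4}
Suppose $(\zeta,\eta)\prec(\zeta',\eta')$ iff either $\eta<\eta'$, or $\eta=\eta'$ and $\zeta<\zeta'$. Then $\bb\geq\lambda$.
\end{fact}

\begin{proof}
Given $\nu<\lambda$ reals, choose $(\zeta_\xi,\eta_\xi)$ and $\eta$ as in the last proof. This time $(\zeta_\xi,\eta_\xi)\prec(0,\eta)$ for
all $\xi$, so $d_{(0,\eta)}$ dominates all the given reals by Lemma~\ref{generic}~(iii).
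\end{proof}

Since $\bb\leq\dd\leq\lambda$ by Fact~\ref{f1}, this proves Theorem C.

\section{Supplements and problems}\label{problems}

For Main Theorem A alone, $\HH$, the $d_i$ and the stems can be deleted throughout. The large extension is then just a
product of collapses followed by a measure algebra.

Brendle's algebras carry strictly positive finitely additive measures, and he uses this to keep $\add(\N)$ small and $\cof(\N)$
large. The same can be done here. By Kelley's theorem~\cite{Ke59}, a Boolean algebra carries such a measure provided its nonzero
elements are the union of sets $Q_n$, $n\geq1$, for which there are $\delta_n>0$ such that every sequence of $N\geq 1$ members of $Q_n$ has a
subsequence of length at least $\delta_nN$ with nonzero product.

\begin{prop}\label{measure}
$\AA$ carries a strictly positive finitely additive measure.
\end{prop}

\begin{proof}
Fix a probability distribution $w$ on $\omlom$ giving each point positive mass, and put $w(\sigma)=\prod_{i\in\dom(\sigma)}w(\sigma(i))$.
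The sets $Q_n=\bigcup\{\AA(1/n,\sigma):w(\sigma)\geq1/n\}$ have union $\AA\sem\{\zero\}$. Let $a_k\in\AA(1/n,\sigma_k)$ with
$w(\sigma_k)\geq1/n$ for $k<N$. A function on $\bigcup_k\dom(\sigma_k)$ with independent $w$-distributed values extends $\sigma_k$ with
probability $w(\sigma_k)$. So some function extends at least $N/n$ of the $\sigma_k$. By the Main Lemma, more than $N/n^2$ of the $a_k$ have
nonzero product.
\end{proof}

Forcing with a cBa that carries such a measure neither increases $\add(\N)$ nor decreases $\cof(\N)$. This is Kamburelis' theorem on
slaloms~\cite[Proposition 1.1]{Ka89} combined with Bartoszy\'nski's characterization of the two cardinals~\cite[Theorem 2.3.9]{BJ95}.
Moreover, $\AA$ is ccc of size at most $\lambda^{\aleph_0}$, so it preserves the value of $\cc$ if $\lambda\leq\cc$. We thus recover the
additional values obtained with Main Theorem B in~\cite[Section 6]{Br23}.

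\begin{cor}
If $\add(\N)=\aleph_1$ and $\cof(\N)=\cc=\nu\geq\lambda$ hold in $V$, then they hold in $V^*$. \hfill$\Box$
\end{cor}

We have not compared $\AA$ with the algebras of~\cite{Br23}, so our results do not decide the conjectures made there about those
particular models.

\begin{question}
If $\HH$ is omitted, is $\AA$ forcing equivalent to the shattered iteration of Cohen forcing?
\end{question}

Finally, the proof of the Main Lemma uses nothing about how the sets $A_i$ are positioned relative to each other. The ccc is therefore
no obstacle to index sets of higher dimension.

\begin{question}
Which further constellations of Cicho\'n's diagram with $\aleph_1<\cov(\M)<\non(\M)$ arise from other choices of $I$, $\prec$ and the $A_i$?
\end{question}

\end{document}
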